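\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Hs}{\mathbb H}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathbf d}
\newcommand{\rr}{\mathbf r}
\newcommand{\lipc}{\operatorname{Lip_c}}
\newcommand{\liploc}{\operatorname{Lip_{loc}}}
\newcommand{\spa}{\operatorname{Span}}
\newcommand{\restrict}[1]{\lfloor_{#1}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\title[Metric currents and singular measures]{Metric currents, singular measures, and Carnot groups}
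\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Williams characterized the metric currents of absolutely continuous mass in a Carnot group. We extend his characterization to every Radon measure whose singular part is carried by countably many sets that embed bi-Lipschitz in Hilbert space. In $\R^d$ this is no restriction, and we obtain a complete description of the Ambrosio--Kirchheim currents in all dimensions: a $k$-vector measure $\tau\mu$ is a metric current if and only if $\tau$ is tangent to the decomposability bundle of $\mu$. The main step is a dimension-free div--curl estimate for vector fields that need not commute. We also show that the characterization fails for certain singular measures in every nonabelian Carnot group with two commuting horizontal directions, and we answer in the negative a question of Williams.
\end{abstract}

\maketitle

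\section{Introduction}

The currents of Ambrosio and Kirchheim \cite{AK} are functionals on tuples of Lipschitz functions. The axiom that is hard to verify for a given functional is joint continuity in those functions. Williams \cite{Wi} decided when it holds for a $k$-vector field integrated against the Haar measure of a Carnot group.

Here we replace Haar measure by singular measures. In abelian groups we can allow every Radon measure, which determines all metric currents of locally finite mass in Euclidean space. In nonabelian groups we extend the theorem of Williams to a class of singular measures, and find a new obstruction outside that class.

\subsection*{Metric currents and flat chains.}
All currents in this paper have locally finite mass. On smooth forms, a metric $k$-current in $\R^d$ acts as a $k$-vector measure $\tau\mu$, and this action determines it \cite[Theorem 5.5]{La}. The problem is to say which measures $\tau\mu$ occur.

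The flat chain conjecture \cite[\S 11]{AK} proposed that, for compact supports, they are the flat chains of finite mass. This was proved for $k=1$ by Schioppa \cite{Sc}, and for $k=d$ by De Philippis and Rindler \cite{DR}. Very recently Alberti, Bellettini, Marchese and Tak\'a\v c \cite{ABMT} disproved it for every $2\le k<d$. Bouafia and De Pauw \cite{BD2} have described the difference between the two classes in terms of tensor norms.

A necessary geometric condition is known. Alberti and Marchese \cite{AM1} attach to a Radon measure $\mu$ its \emph{decomposability bundle} $V(\mu,x)\subseteq\R^d$. Roughly, this is the span of the directions in which parts of $\mu$ decompose into pieces of rectifiable curves. Every Lipschitz function $g$ has a differential $d_Vg$ along $V(\mu,x)$ at $\mu$-almost every $x$. Alberti, Bate and Marchese \cite{ABM} showed that a metric current satisfies $\tau(x)\in\bigwedge^kV(\mu,x)$ almost everywhere, and that this condition gives continuity in each Lipschitz function separately. We prove that it gives joint continuity.

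\subsection*{Precurrents.}
Let $\mu$ be a Radon measure on a locally compact separable metric space. A \emph{$\mu$-precurrent} is a finite sum of functionals
\begin{equation}\label{pre}
T(f\,dg^1\wedge\dotsb\wedge dg^k)=\int f\lambda\,\det(X_ig^j)\,d\mu ,
\end{equation}
where $\lambda\in L^1_{\rm loc}(\mu)$ and $X_1,\dotsc,X_k$ are derivations with respect to $\mu$ (see Section \ref{derivations}). For Haar measure on a Carnot group these are the precurrents of \cite{Wi}. The use of Weaver's derivations \cite{We} to represent currents of arbitrary mass is due to Schioppa \cite{Sc}. Our positive results all rest on the following theorem.

\begin{theorem}\label{hilbert}
Let $Z$ be a locally compact separable metric space that admits a bi-Lipschitz embedding into a Hilbert space, and let $\mu$ be any Radon measure on $Z$. Then every $\mu$-precurrent is a metric current.
\end{theorem}

\subsection*{Currents in Euclidean spaces.}
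Together with the known one-dimensional theory, Theorem \ref{hilbert} gives a description that takes the place of the flat chain conjecture.

\begin{theorem}\label{euclid}
Let $1\le k\le d$, let $\mu$ be a Radon measure on $\R^d$, and let $\tau\in L^1_{\rm loc}(\mu;\bigwedge^k\R^d)$. The following are equivalent.
\begin{enumerate}
\item $\tau\mu$ extends from smooth forms to a metric current.
\item For every constant $(k-1)$-covector $\alpha$, the $1$-current $(\tau\restrict{\alpha})\mu$ is a locally flat chain.
\item $\tau(x)\in\bigwedge^kV(\mu,x)$ for $\mu$-almost every $x$.
\end{enumerate}
The extension is then given by $\int f\langle d_Vg^1\wedge\dotsb\wedge d_Vg^k,\tau\rangle\,d\mu$.
\end{theorem}

The new implication is $(3)\Rightarrow(1)$ for $2\le k<d$. To our knowledge, it was previously available only for flat chains and for currents obtained from the example in \cite{ABMT}. There, condition (3) is verified first, and continuity is then proved by an almost-orthogonality argument that depends on the particular construction. By Theorem \ref{euclid}, this second step is automatic.

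\subsection*{Currents in Carnot groups.}
Let $\G$ be a Carnot group with horizontal layer $V_1$, equipped with its Carnot--Carath\'eodory metric. A smooth $1$-form is \emph{vertical} if it vanishes on the horizontal bundle. The main theorem of \cite{Wi} (Theorem 1.4 there) says that a precurrent $T$ with respect to Haar measure is a current if and only if
\begin{equation}\label{vertical}
T\restrict{\theta}=0\quad\text{and}\quad T\restrict{d\theta}=0\qquad\text{for every vertical $1$-form }\theta ,
\end{equation}
and that every current satisfies \eqref{vertical}. For $k=1$ the second condition is void. We strengthen this as follows.

\begin{theorem}\label{carnot}
Let $\mu$ be a Radon measure on a Carnot group $\G$. Suppose that its singular part with respect to Haar measure is concentrated on countably many Borel sets, each of which embeds bi-Lipschitz in a Hilbert space. Then a $\mu$-precurrent of dimension $k\ge2$ is a current if and only if it satisfies \eqref{vertical}.
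\end{theorem}

The theorem of Williams is the case of vanishing singular part, and we use it in the proof. The hypothesis holds for all $\mu$ when $\G$ is abelian. In any $\G$, it allows an arbitrary measure on a dilation-invariant abelian subgroup, horizontal or not, because such a subgroup is bi-Lipschitz to a product of snowflaked Euclidean spaces. The hypothesis cannot be omitted.

\begin{theorem}\label{counter}
Let $\G$ be a nonabelian Carnot group, let $k\ge2$, and let $u_1,\dotsc,u_k\in V_1$ be linearly independent and commuting. There is a compactly supported Radon measure $\mu$ for which the left-invariant fields $u_i$ are derivations, and for which the $\mu$-precurrent $T=u_1\wedge\dotsb\wedge u_k\,\mu$ satisfies \eqref{vertical} and is a Riemannian flat chain, but $T$ agrees on smooth forms with no Carnot--Carath\'eodory current.
\end{theorem}

In the Heisenberg groups $\Hs^n$, $n\ge2$, this measure lies on an arbitrarily small $C^1$ perturbation of an abelian subgroup to which Theorem \ref{carnot} applies.

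Williams proved that a current for a left-invariant Riemannian metric which satisfies \eqref{vertical} is a Carnot--Carath\'eodory current, provided that its mass is absolutely continuous or that it is locally normal \cite[Corollary 1.5, Theorem 1.6]{Wi}. He asked whether the proviso can be removed. It cannot.

\begin{corollary}\label{question}
Let $\G$ be nonabelian, and suppose $V_1$ contains $k\ge1$ linearly independent commuting vectors. Then some Riemannian metric $k$-current satisfying \eqref{vertical} is not induced by a Carnot--Carath\'eodory current. In particular this happens for $k=1$ in every nonabelian $\G$, and for all $1\le k\le n$ in $\Hs^n$.
\end{corollary}

The case $k=1$ is elementary. For a related example see Franchi and Pansu \cite[Example 6.6]{FP}, who compare metric, horizontal and Rumin currents in $\Hs^n$. (Their Theorem 1.1(1) is worded for currents of finite mass. It must be read for normal currents, as in the diagram that accompanies it.) We do not obtain a necessary and sufficient condition for arbitrary measures on nonabelian groups.

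\subsection*{The method.}
If two measure-preserving vector fields commute, then $\int(X_1g\,X_2h-X_2g\,X_1h)=0$, by the integration by parts behind the div--curl lemma \cite{Mu}. In our setting there is no bound on $[X_1,X_2]$. We replace the two flows by Markov operators, and pass from small scales to large ones by repeatedly either doubling both steps or replacing them with averaged diagonal steps. In Hilbert space, the energy lost in this process bounds the sum over all scales of the squared commutators. A suitable discrete Jacobian is conserved up to products of a commutator and a second difference, and these errors are therefore summable.

Paying for second differences with a loss of energy is the mechanism behind the Markov convexity of Hilbert space \cite{LNP}. Square sums of commutators also appear in the Heisenberg inequalities of \cite{LN}.

\subsection*{Organization of the paper.}
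Sections \ref{notation} and \ref{derivations} contain the definitions and the results we quote. Section \ref{markov} studies one step of the process just described, and Section \ref{divfree} iterates it. In Section \ref{almost} we pass to almost invariant measures and to determinants of any size. Theorems \ref{hilbert}, \ref{euclid} and \ref{carnot} are proved in Section \ref{general}. Theorem \ref{counter} and Corollary \ref{question} are proved in Section \ref{singular}.

\section{Notation}\label{notation}

We write $L(g)$ for the Lipschitz constant of $g$, and $|E|$ for the Lebesgue measure of a set $E$. Throughout, $Z$ is a locally compact separable metric space. A sequence converges in $\liploc(Z)$ if it converges pointwise with Lipschitz constants bounded on each compact set. For convergence in $\lipc(Z)$, the supports must also lie in one compact set.

As in \cite{La,Wi}, a \emph{$k$-current} is a multilinear functional $T(f\,dg^1\wedge\dotsb\wedge dg^k)$ on $\lipc(Z)\times\liploc(Z)^k$ with three properties. It is jointly sequentially continuous. It vanishes if some $g^j$ is constant on the support of $f$. Finally, it is bounded by $\prod_jL(g^j)\int|f|\,d\nu$ for some Radon measure $\nu$; the least such $\nu$ is the mass $\|T\|$. Restrictions of currents by Borel sets and by forms are currents, as are local limits of currents in mass.

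The Lie algebra of $\G$ is $V_1\oplus\mathfrak v$, where $\mathfrak v$ is the sum of the higher layers $V_2,V_3,\dotsc$. We identify it with $\G$ by the exponential map, and we identify $u\in V_1$ with its left-invariant vector field. The distance from the identity to $\sum y_i$, $y_i\in V_i$, is comparable to $\sum|y_i|^{1/i}$. By convolution, a Lipschitz function on $\G$ is a locally uniform limit of smooth functions with no larger Lipschitz constant or supremum norm \cite[Section 7]{Wi}.

\section{Derivations and precurrents}\label{derivations}

\begin{definition}
A \textbf{derivation} with respect to a Radon measure $\mu$ on $Z$ is a linear map $X\colon\liploc(Z)\to L^\infty_{\rm loc}(\mu)$ such that $f\,dg\mapsto\int f\,Xg\,d\mu$ is a $1$-current of mass at most $C\mu$, for some constant $C$.
\end{definition}

The basic properties of currents (\cite[Theorem 3.5]{AK}, \cite[Sections 2--4]{La}) show that derivations form a module over $L^\infty(\mu)$, and that for compact $K\subseteq Z$:
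\begin{enumerate}
\item[(D1)] $|Xg|\le CL(g|_K)$ almost everywhere on $K$.
\item[(D2)] If $g_n\to g$ in $\liploc(Z)$, then $Xg_n\to Xg$ weak* in $L^\infty(\mu\restrict K)$.
\item[(D3)] $X(\phi(g^1,\dotsc,g^N))=\sum_a\partial_a\phi(g^1,\dotsc,g^N)\,Xg^a$ for smooth $\phi$.
\end{enumerate}
By (D1) and McShane's extension theorem, $X$ induces a derivation on $K$ with respect to $\mu\restrict K$. The notion is invariant under bi-Lipschitz maps.

A precurrent \eqref{pre} satisfies every axiom for currents except possibly joint continuity. In a Carnot group, (D3) applied to the coordinate functions shows that it acts on smooth forms as a $k$-vector measure $\tau\mu$. Thus \eqref{vertical} is a pointwise condition on $\tau$, and it passes to restrictions by Borel sets.

Suppose $\mu$ is absolutely continuous with respect to Haar measure. By \cite[Theorem 1.3]{Wi}, a derivation is then Pansu differentiation along a bounded horizontal field, so a $\mu$-precurrent is a precurrent in the sense of \cite{Wi}. Conversely, left-invariant horizontal fields are derivations for Haar measure \cite[Section 8]{Wi}.

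In $\R^d$ the $1$-currents are known. The following statement combines \cite{Sc}, \cite[Section 6]{AM1}, \cite{AM2} and \cite[Theorems 5.3 and 5.8]{ABM}. It is used only for Theorem \ref{euclid}.

\begin{theorem}\label{onedim}
Let $\mu$ be a Radon measure on $\R^d$ and let $u\in L^1_{\rm loc}(\mu;\R^d)$. Then $u\mu$ extends to a metric $1$-current if and only if it is a locally flat chain, and if and only if $u(x)\in V(\mu,x)$ for $\mu$-almost every $x$. The extension is $f\,dg\mapsto\int f\langle d_Vg,u\rangle\,d\mu$.
\end{theorem}

\section{Markov operators}\label{markov}

In this section and the next, $m$ is a measure on $\R^N$ with smooth positive density, finite second moment, and total mass at most $1$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(m)$. Operators act componentwise on vector-valued functions, and $z$ is the identity map of $\R^N$. No constant depends on $N$ or $m$.

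\begin{definition}
A \textbf{Markov operator} is a finite convex combination $Af=\sum_i\lambda_i\,f\circ\phi_i$, where the $\phi_i$ are diffeomorphisms preserving $m$.
\end{definition}

Markov operators are contractions, and they are closed under products, adjoints and averages. We attach three nonnegative quadratic forms to $A$:
\begin{align*}
v_A(f)&=\|f\|^2-\|Af\|^2,\\
e_A(f)&=2\langle f,(1-A)f\rangle=\|(1-A)f\|^2+v_A(f),\\
q_A(f)&=\|(2-A-A^*)f\|^2+v_A(f)+v_{A^*}(f).
\end{align*}
Note that $e_{A^*}=e_A$, $v_A=\frac12e_{A^*A}$, and $e_A(f)=\sum_i\lambda_i\|f\circ\phi_i-f\|^2$. Hence, for Lipschitz $f$,
\begin{equation}\label{dominate}
e_A(f)\le L(f)^2e_A(z),\qquad v_A(f)\le L(f)^2v_A(z).
\end{equation}
This is where the Euclidean structure of the distance is used.

\subsection*{Doubling and rotation}
For a pair of Markov operators put
\[
\dd(A,B)=(A^2,B^2),\qquad \rr(A,B)=(P,Q)=\Bigl(\frac{AB+BA}2,\frac{A^*B+BA^*}2\Bigr).
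\]
We use the following quadratic forms, each of which depends on the pair $(A,B)$:
\[
E=e_A+e_B,\qquad \Gamma=q_A+q_B,\qquad D=\Gamma+\Gamma\circ\dd+\Gamma\circ\rr .
\]

\begin{lemma}\label{energy}
$E\circ\dd=4E-\Gamma$ and $E\circ\rr\le2E+\frac12\Gamma$.
\end{lemma}

\begin{proof}
Expanding $(2-A-A^*)^2$ gives $q_A(f)=\langle f,(6-8A+2A^2)f\rangle=4e_A(f)-e_{A^2}(f)$. This is the first claim. For the second,
\begin{align*}
e_P(f)+e_Q(f)&=4\|f\|^2-\langle(A+A^*)f,(B+B^*)f\rangle\\
&=2E(f)-\langle(2-A-A^*)f,(2-B-B^*)f\rangle ,
\end{align*}
and the last inner product is at most $\frac12\Gamma(f)$ in absolute value.
\end{proof}

\subsection*{Second differences and commutators}
Let $\cA$ be the free real unital algebra on the four \emph{letters} $A,A^*,B,B^*$, with the obvious involution. A \emph{word} is a product of letters. Elements of $\cA$ can be evaluated at any pair of Markov operators. The formulas for $\dd$ and $\rr$ define $*$-endomorphisms of $\cA$, by substitution.

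Let $\varrho\colon\cA\to\R[s^{\pm1},t^{\pm1}]$ be the homomorphism sending the letters to $s,s^{-1},t,t^{-1}$, and let $\mathfrak m$ be the ideal $(s-1,t-1)$. Put
\[
\cI_1=\varrho^{-1}(\mathfrak m)\ \supset\ \cI_2=\varrho^{-1}(\mathfrak m^2)\ \supset\ \cK=\ker\varrho .
\]
These are two-sided ideals, closed under the involution. Write
\[
a=A-1,\qquad b=B-1,\qquad c=AB-BA=ab-ba .
\]
Then $\cI_1$ is spanned by the nonconstant monomials in $a,a^*,b,b^*$. The ideal $\cI_2$ is spanned by $a+a^*$, $b+b^*$ and the monomials of degree at least two. The ideal $\cK$ is spanned by the differences of words with the same image under $\varrho$.

Let $\cU$ be the two-sided ideal generated by the elements $1-U^*U$, where $U$ is a letter. Then $\cK=\cU+\cA c\cA$. Finally, let
\[
\cN=\cU+\cI_2\cK+\cK\cI_2 .
\]
The next lemma shows that the elements of $\cN$ produce errors of second order.

\begin{lemma}\label{second}
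The following estimates hold for all pairs of Markov operators, all $f\in L^2(m)$, and all $1$-Lipschitz functions $g,h$. The constants depend only on the indicated element of $\cA$.
\begin{enumerate}
\item If $x\in\cI_2$, then $\|xf\|^2\le C_xD(f)$.
\item If $w$ is a word, then $v_w(f)\le C_wD(f)$.
\item If $x\in\cK$, then $\|xh\|^2\le C_xD(z)$.
\item If $x\in\cN$, then $|\langle g,xh\rangle|\le C_xD(z)^{1/2}\bigl(D(g)+D(h)\bigr)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two identities, valid for all Markov operators $U,U'$:
\begin{align}
v_{(U+U')/2}(f)&=\tfrac12v_U(f)+\tfrac12v_{U'}(f)+\tfrac14\|(U-U')f\|^2,\label{average}\\
v_{UU'}(f)&=v_{U'}(f)+v_U(U'f).\label{product}
\end{align}

(1) The elements $x\in\cA$ that satisfy such an estimate form a left ideal $\mathcal L$. By the definition of $\Gamma$, it contains $a+a^*$ and $b+b^*$. Since $0\le1-A^*A\le1$, we have $\|(1-A^*A)f\|^2\le v_A(f)$. So $\mathcal L$ contains $A^*A-1=a+a^*+a^*a$, and hence $a^*a$. In the same way it contains $aa^*$, and then also $a^2=a(a+a^*)-aa^*$ and $(a^*)^2$. The same holds for $b$.

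Applying \eqref{average} to $P$, $P^*$ and $Q$ shows that $\mathcal L$ contains $[a,b]$, $[a^*,b^*]$ and $[a^*,b]$. Therefore, modulo $\mathcal L$,
\[
b^*a^*\equiv a^*b^*\equiv-a^*b\equiv-ba^*\equiv ba\equiv ab,\qquad ab^*\equiv-ab,\qquad b^*a\equiv-b^*a^*.
\]
As $q_P\le D$, the ideal $\mathcal L$ also contains
\[
P+P^*-2=a+a^*+b+b^*+\tfrac12(ab+ba+a^*b^*+b^*a^*)\equiv2ab .
\]
Thus it contains all monomials of degree two, and so all of $\cI_2$.

(2) Let $U,U'$ be letters with $U'\ne U^*$. Then $UU'$ is either the square of a letter or one of the two terms of $P$, $P^*$, $Q$ or $Q^*$. By \eqref{average} and \eqref{product},
\[
v_U(U'f)\le v_{UU'}(f)\le2D(f).
\]
Also $v_U(f)\le D(f)$. Modulo $\cI_2$, any word $w$ is a linear combination of $1$ and the letters other than $U^*$. Since $v_U^{1/2}$ is a seminorm bounded by $\|\cdot\|$, part (1) gives $v_U(wf)\le C_wD(f)$. Now use \eqref{product} and induction on the length of the word.

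(3) Let $w,w'$ be words with $\varrho(w)=\varrho(w')$, and let $y=w^*w'$. By \eqref{dominate},
\[
\|wh-w'h\|^2\le2\|h\|^2-2\langle wh,w'h\rangle=e_y(h)\le e_y(z)=\|(1-y)z\|^2+v_y(z).
\]
Since $1-y\in\cK\subset\cI_2$, we may apply (1) and (2) to each component of $z$ and add.

(4) For $x=x_1x_2$ with one factor in $\cI_2$ and the other in $\cK$, use $|\langle g,xh\rangle|\le\|x_1^*g\|\,\|x_2h\|$ together with (1) and (3). The ideal $\cU$ is spanned by elements $x=w^*(1-U^*U)w'$ with $w,w'$ words. For these, the Cauchy--Schwarz inequality, \eqref{product} and \eqref{dominate} give
\[
|\langle g,xh\rangle|^2\le v_U(wg)\,v_U(w'h)\le v_{Uw}(g)\,v_{Uw'}(z),
\]
and (2) applies.
\end{proof}

\subsection*{A discrete Jacobian}
We will double with probability $\frac34$ and rotate with probability $\frac14$. These moves multiply areas by $4$ and by $2$, which leads to the linear map
\[
\Psi=\tfrac3{16}\,\dd+\tfrac18\,\rr\colon\cA\to\cA .
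\]

\begin{lemma}\label{jacobian}
There is an element $J\in\cA$ such that $\Psi J-J\in\cN$, and $J-c$ is a linear combination of monomials in $a,b$ of degree at least three.
\end{lemma}

\begin{proof}
Under $\varrho$, the maps $\dd$ and $\rr$ correspond to the substitutions $(s,t)\mapsto(s^2,t^2)$ and $(s,t)\mapsto(st,s^{-1}t)$. So they preserve $\cI_1$, $\cI_2$ and $\cK$. Each sends a letter to an element $\frac12(w+w')$, where $w,w'$ are words with $\varrho(w)=\varrho(w')$. Modulo $\cU$,
\[
1-\tfrac14(w+w')^*(w+w')\equiv\tfrac14(w-w')^*(w-w')\in\cI_2\cK .
\]
Hence $\dd$ and $\rr$ preserve each of the spaces
\[
\cN\ \subset\ \cK_2=\cN+\cI_1\cK\cI_1\ \subset\ \cK_1=\cN+\cI_1\cK+\cK\cI_1 .
\]

By the Leibniz rule, the commutator of two words is additive in each word modulo $\cK_1$. Also $[U^*U,w]\in\cU$ for a letter $U$. Thus, if $\varrho(w)=s^it^j$ and $\varrho(w')=s^{i'}t^{j'}$, then $[w,w']\equiv(ij'-ji')c$ modulo $\cK_1$. It follows that
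\begin{equation}\label{leading}
\dd c\equiv4c,\qquad\rr c\equiv2c,\qquad\Psi c\equiv c\pmod{\cK_1}.
\end{equation}

Let $W=\spa(a,b)$, with $a,b$ orthonormal, so that $\cI_1=W\oplus\cI_2$. Modulo $\cI_2$, the map $\dd$ acts on $W$ as multiplication by $2$. The map $\rr$ sends $a,b$ to $a+b,\,b-a$, so it acts as $\sqrt2\,O$ for a rotation $O$. Because $\cK=\cU+\cA c\cA$, the maps
\[
W\oplus W\to\cK_1/\cK_2,\ \ (x,y)\mapsto xc+cy,\qquad W\otimes W\to\cK_2/\cN,\ \ x\otimes y\mapsto xcy
\]
are onto. By \eqref{leading}, the action of $\Psi-1$ on the two quotients is induced by
\[
\tfrac12+\tfrac{\sqrt2}4\,(O\oplus O)\qquad\text{and}\qquad2+\tfrac12\,(O\otimes O),
\]
respectively. Both operators are invertible. So $\Psi-1$ is onto on both quotients, and therefore on $\cK_1/\cN$. Hence there is $J_1$ in the span of $Wc$, $cW$ and $WcW$ with $(\Psi-1)J_1\equiv c-\Psi c$ modulo $\cN$. Take $J=c+J_1$.
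\end{proof}

\section{Divergence-free vector fields}\label{divfree}

We now prove the basic estimate. It involves no derivative of the fields $X_i$.

\begin{proposition}\label{divcurl}
There is an absolute constant $C$ with the following property. Let $X_1,X_2$ be smooth vector fields on $\R^N$, with $|X_i|\le1$, whose flows preserve $m$. Let $Y_1,Y_2$ be $\Lambda$-Lipschitz vector fields with $\sum_i\|X_i-Y_i\|^2\le\delta$. Then for all smooth $1$-Lipschitz functions $g,h$ and all $R>0$,
\[
\Bigl|\int(X_1g\,X_2h-X_2g\,X_1h)\,dm\Bigr|\le C(\delta+\Lambda R)^{1/2}+\frac{C\|g\|_\infty}R .
\]
\end{proposition}

\begin{proof}
Fix $0<\ell_0<R$. Let $A_0$ and $B_0$ be composition with the time-$\ell_0$ flows of $X_1$ and $X_2$. Let $\xi_0=(\ell_0,0)$ and $\eta_0=(0,\ell_0)$. Define a random sequence, with independent choices at each step, by
\[
(A_{n+1},B_{n+1};\xi_{n+1},\eta_{n+1})=
\begin{cases}
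(\dd(A_n,B_n);\,2\xi_n,\,2\eta_n)&\text{with probability }\frac34,\\
(\rr(A_n,B_n);\,\xi_n+\eta_n,\,\eta_n-\xi_n)&\text{with probability }\frac14 .
\end{cases}
\]
The vectors $\xi_n,\eta_n\in\R^2$ are orthogonal and have a common length $\ell_n$, which is multiplied by $2$ or $\sqrt2$ at each step. Let $\sigma$ be the first $n$ with $\ell_n\ge R$. This is a bounded stopping time, and $\ell_\sigma<2R$.

We write $\Ex_n$ for expectation conditional on the first $n$ choices, and $E_n,\Gamma_n,D_n$ for the forms attached to $(A_n,B_n)$. Put
\[
\cE_n(f)=\ell_n^{-2}E_n(f),\qquad S(f)=\Ex\sum_{n<\sigma}\ell_n^{-2}D_n(f).
\]

\emph{Step 1: the loss of energy.} By Lemma \ref{energy},
\[
\Ex_n\cE_{n+1}(f)\le\cE_n(f)-\tfrac18\ell_n^{-2}\Gamma_n(f).
\]
In particular $\cE_n(f)$ is a nonnegative supermartingale. The definition of $D$ gives $\ell_n^{-2}D_n\le\ell_n^{-2}\Gamma_n+8\,\Ex_n(\ell_{n+1}^{-2}\Gamma_{n+1})$. Summing, we get
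\begin{equation}\label{square}
S(f)\le9\,\Ex\sum_{n\le\sigma}\ell_n^{-2}\Gamma_n(f)\le72\bigl(\cE_0(f)-\Ex\,\cE_{\sigma+1}(f)\bigr).
\end{equation}
Since $|X_i|\le1$, we have $\cE_0(f)\le2$ for $f=g,h,z$. Thus $S(g)$ and $S(h)$ are at most $144$.

\emph{Step 2: the identity map loses little energy.} For $\xi\in\R^2$ let $Y_\xi=\xi^1Y_1+\xi^2Y_2$. Put $y=\|Y_1\|^2+\|Y_2\|^2$ and
\[
F_n=\ell_n^{-2}\bigl(\langle Y_{\xi_n},(A_n-1)z\rangle+\langle Y_{\eta_n},(B_n-1)z\rangle\bigr).
\]
We have $\|Y_{\xi_n}\|^2+\|Y_{\eta_n}\|^2=\ell_n^2y$ and $e_U(z)\ge\|(U-1)z\|^2$. Hence
\begin{equation}\label{lower}
\cE_n(z)-2F_n+y\ge\ell_n^{-2}\bigl(\|(A_n-1)z-Y_{\xi_n}\|^2+\|(B_n-1)z-Y_{\eta_n}\|^2\bigr)\ge0 .
\end{equation}
For $n=0$ the first inequality is an equality, since $A_0$ and $B_0$ are unitary. Its right side then tends to $\sum_i\|X_i-Y_i\|^2\le\delta$ as $\ell_0\to0$.

We claim that $F_n$ is nearly constant. For a Lipschitz field $Y$ let $\lambda(U)=\langle Y,(U-1)z\rangle$. By \eqref{dominate}, for Markov operators $U,U'$,
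\begin{align*}
|\lambda(UU')-\lambda(U)-\lambda(U')|&=|\langle(U^*-1)Y,(U'-1)z\rangle|\le L(Y)\,e_U(z)^{1/2}e_{U'}(z)^{1/2},\\
|\lambda(U)+\lambda(U^*)|&\le e_U(Y)^{1/2}e_U(z)^{1/2}\le L(Y)\,e_U(z).
\end{align*}
So, up to errors of at most $CL(Y)E(z)$, the values of $\lambda$ at $A^2$, $B^2$, $P$, $Q$ are
\[
2\lambda(A),\qquad2\lambda(B),\qquad\lambda(A)+\lambda(B),\qquad\lambda(B)-\lambda(A).
\]
We apply this with $Y=Y_{\xi_{n+1}}$ and $Y=Y_{\eta_{n+1}}$, whose Lipschitz constants are at most $C\Lambda\ell_n$. For a doubling, the main terms of $F_{n+1}$ add up to $F_n$. They do so for a rotation as well, because
\[
\langle Y_\xi+Y_\eta,(a+b)z\rangle+\langle Y_\eta-Y_\xi,(b-a)z\rangle=2\langle Y_\xi,az\rangle+2\langle Y_\eta,bz\rangle .
\]
Therefore $|F_{n+1}-F_n|\le C\Lambda\ell_n\cE_n(z)$.

The sequence $\ell_n$ takes each value $2^{i/2}\ell_0$ at most once. By optional stopping, the expectation of $\cE_n(z)$ at the first time when $\ell_n\ge2^{i/2}\ell_0$ is at most $2$. So
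\[
\Ex\,|F_{\sigma+1}-F_0|\le C\Lambda\sum_{i\ge0:\ 2^{i/2}\ell_0<2R}2^{i/2}\ell_0\le C\Lambda R .
\]
Combining this with \eqref{square}, and with \eqref{lower} for $n=\sigma+1$, we obtain
\begin{equation}\label{smallz}
S(z)\le72\bigl(\cE_0(z)-2F_0+y\bigr)+C\Lambda R\le C(\delta+\Lambda R)+o(1)\qquad\text{as }\ell_0\to0 .
\end{equation}

\emph{Step 3: the Jacobian is nearly conserved.} With $J$ from Lemma \ref{jacobian}, put $j_n=\ell_n^{-2}\langle g,J(A_n,B_n)h\rangle$. Then
\[
\Ex_nj_{n+1}-j_n=\ell_n^{-2}\langle g,(\Psi J-J)(A_n,B_n)h\rangle .
\]
Here $\Psi J-J$ is one fixed element of $\cN$. Lemma \ref{second}(4) and the Cauchy--Schwarz inequality give
\begin{equation}\label{conserved}
|\Ex\,j_\sigma-j_0|\le CS(z)^{1/2}\bigl(S(g)+S(h)\bigr)^{1/2}\le CS(z)^{1/2}.
\end{equation}
Every monomial of $J$ ends in $a$ or $b$, so $\|Jh\|\le CE(h)^{1/2}$. Hence
\begin{equation}\label{top}
\Ex\,|j_\sigma|\le\frac{C\|g\|_\infty}R\,\Ex\,\cE_\sigma(h)^{1/2}\le\frac{C\|g\|_\infty}R .
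\end{equation}

Finally, let $\ell_0\to0$ and evaluate $a,b$ at $(A_0,B_0)$. For smooth Lipschitz $f$, the functions $af/\ell_0$, $a^*f/\ell_0$, $bf/\ell_0$, $b^*f/\ell_0$ converge in $L^2(m)$ to $X_1f$, $-X_1f$, $X_2f$, $-X_2f$. The operators $a,b$ are uniformly bounded and tend strongly to zero. Moving the first factor of each monomial onto $g$, we see that monomials of degree at least three contribute nothing to the limit of $j_0$. Therefore
\[
\lim_{\ell_0\to0}j_0=\lim_{\ell_0\to0}\frac{\langle a^*g,bh\rangle-\langle b^*g,ah\rangle}{\ell_0^2}=-\int(X_1g\,X_2h-X_2g\,X_1h)\,dm .
\]
The proposition now follows from \eqref{smallz}, \eqref{conserved} and \eqref{top}.
\end{proof}

\section{Almost invariant measures}\label{almost}

In this section $e_1,\dotsc,e_d$ is the standard basis of $\R^d$, and $0<\delta\le1\le M$.

\begin{definition}
A compactly supported measure $\nu$ on $\R^d$, of total mass at most $1$, is \textbf{$(\delta,M)$-invariant along $e_i$} if
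\[
\Bigl|\int\partial_ig\,d\nu\Bigr|\le\delta L(g)+M\|g\|_\infty
\]
for every bounded smooth Lipschitz function $g$.
\end{definition}

\begin{proposition}\label{multilinear}
There are constants $C_k$ and $M'=M'(k,\delta,M)$, independent of $d$, with the following property. Let $\nu$ be $(\delta,M)$-invariant along $e_1,\dotsc,e_k$. Let $g^1,\dotsc,g^k$ be smooth Lipschitz functions, with $g^1$ bounded and $L(g^j)\le1$ for $j\ge2$. Then
\[
\Bigl|\int\det(\partial_ig^j)_{i,j\le k}\,d\nu\Bigr|\le C_k\delta^{2^{1-k}}L(g^1)+M'\|g^1\|_\infty .
\]
\end{proposition}

\begin{proof}
The case $k=1$ is the definition.

\emph{The case $k=2$.} We may assume $L(g^1)=1$ and $\nu\neq0$. We begin with a duality argument of the kind used for $1$-currents in \cite{MM,BD1}. The Hahn--Banach theorem, applied to the embedding $g\mapsto(\nabla g,g)$ of $C_c^\infty$ into $C_0\times C_0$, gives for $i=1,2$ a vector measure $\sigma_i$ and a signed measure $\beta_i$, of total variations at most $\delta$ and $M$, such that
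\[
\int\partial_ig\,d\nu=\int\nabla g\cdot d\sigma_i+\int g\,d\beta_i .
\]
Replace $g$ by $\chi g$, where $\chi$ is a smooth $1$-Lipschitz cutoff with values in $[0,1]$, equal to $1$ near the support of $\nu$. This makes $\sigma_i$ and $\beta_i$ compactly supported, with total variations at most $\delta$ and $2M$.

We remove the divergence by adding a second sheet that carries the opposite flow. Let $s=\delta/M$, and write $[t]$ for the Dirac mass at $t\in\R$. On $\R^d\times\R$, the vector measure
\[
N_i=(e_i\nu-\sigma_i)\otimes([s]-[0])-e_{d+1}\,\beta_i\otimes dt\restrict{[0,s]}
\]
has zero divergence. Let $\psi(t)$ be $2t/s-1$ truncated to $[-1,1]$. Put $Y_i=\psi(t)e_i$ and $\tilde\nu=\nu\otimes([s]+[0])$. Then $N_i=Y_i\tilde\nu+R_i$, where $R_i$ has total variation at most $4\delta$. The measure $m_0=\tilde\nu+|R_1|+|R_2|$ has mass at most $10$ and dominates $|N_i|$. The measure $N_i-Y_im_0$ has total variation at most $12\delta$.

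Let $\gamma_\epsilon$ be a Gaussian mollifier. Put $m_\epsilon=m_0*\gamma_\epsilon$, and define $X_i$ by $X_im_\epsilon=N_i*\gamma_\epsilon$. These fields are smooth, satisfy $|X_i|\le1$, and have flows preserving $m_\epsilon$. Since $Y_i$ is Lipschitz, for small $\epsilon$ we have
\[
\tfrac12\int|X_i-Y_i|^2\,dm_\epsilon\le\int|X_i-Y_i|\,dm_\epsilon\le13\delta .
\]
Regard $g^1,g^2$ as functions independent of $t$. Apply Proposition \ref{divcurl} to $m_\epsilon/10$, with $\Lambda=2M/\delta$ and $R=\delta^2/M$. Then replace $X_i$ by $Y_i$, at a cost of $C\delta$. This gives
\[
\Bigl|\int\psi^2\det(\partial_ig^j)_{i,j\le2}\,dm_\epsilon\Bigr|\le C\delta^{1/2}+CM\delta^{-2}\|g^1\|_\infty .
\]
The integrand is bounded and continuous, so we may let $\epsilon\to0$. Its integral against $m_0$ differs from $2\int\det(\partial_ig^j)\,d\nu$ by at most $C\delta$. This proves the case $k=2$.

\emph{The inductive step.} Let $k\ge3$. By linearity we may assume $L(g^k)\le\frac12$. Then $\Phi(x)=x+g^k(x)e_k$ is a diffeomorphism, and $\Phi$ and $\Phi^{-1}$ are $2$-Lipschitz. The measure
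\[
\nu'=\Phi_\#\bigl(\tfrac12(1+\partial_kg^k)\,\nu\bigr)
\]
is positive, is compactly supported, and has mass at most $1$. Let $i<k$, let $\phi$ be bounded, smooth and Lipschitz, and put $g=\phi\circ\Phi$. The chain rule gives
\[
2\int\partial_i\phi\,d\nu'=\int\partial_ig\,d\nu+\int(\partial_ig\,\partial_kg^k-\partial_kg\,\partial_ig^k)\,d\nu .
\]
By the case $k=2$, the measure $\nu'$ is therefore $(\min(1,C\delta^{1/2}),M'')$-invariant along $e_1,\dotsc,e_{k-1}$, where $M''$ depends only on $\delta$ and $M$.

Now put $\phi^j=g^j\circ\Phi^{-1}$ for $j<k$. We have $(g^1,\dotsc,g^{k-1},x_k+g^k)=(\phi^1,\dotsc,\phi^{k-1},x_k)\circ\Phi$. Taking Jacobians in the first $k$ variables and integrating, we find
\[
\int\det(\partial_ig^j)_{i,j<k}\,d\nu+\int\det(\partial_ig^j)_{i,j\le k}\,d\nu=2\int\det(\partial_i\phi^j)_{i,j<k}\,d\nu' .
\]
The inductive hypothesis, applied to $\nu$ and to $\nu'$, bounds the first and last integrals. The required bound for the middle one follows.
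\end{proof}

\section{Currents with general mass measures}\label{general}

\begin{proof}[Proof of Theorem \ref{hilbert}]
Each instance of the continuity axiom involves only a compact set. So we may assume that $Z$ is a compact subset of a separable infinite-dimensional Hilbert space $H$. Let $X_1,\dotsc,X_k$ be derivations. We claim that
\begin{equation}\label{null}
\lim_{n\to\infty}\int_E\det(X_ig^j_n)\,d\mu=0
\end{equation}
for every Borel set $E\subseteq Z$, whenever the $g_n^j$ are $1$-Lipschitz and $g_n^1\to0$ uniformly. The integrands are uniformly bounded, so the claim says that they tend to zero weak* in $L^\infty(\mu)$. Joint continuity of \eqref{pre} then follows by changing one argument at a time. By the same uniform bound, we may split $E$ into countably many pieces when proving the claim.

Call $g$ a \emph{cylinder function} if it is a smooth Lipschitz function of finitely many linear functionals on $H$. Given any orthonormal basis, every Lipschitz function on $Z$ is a uniform limit of cylinder functions in its coordinates, with no larger Lipschitz constant or supremum norm. Indeed, we can extend the function to $H$, restrict it to the span of the first $N$ basis vectors, mollify, and compose with the orthogonal projection $P_N$.

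For a derivation $X$, apply (D1) to the rational linear combinations of the coordinates. This gives a bounded Borel map $\vec X\colon Z\to H$ with $X\langle v,\cdot\rangle=\langle v,\vec X\rangle$ almost everywhere, for each $v\in H$. By (D3), $Xg=\langle\nabla g,\vec X\rangle$ for cylinder functions. By (D2), $\vec X=0$ implies $X=0$.

It follows that the determinant in \eqref{null} vanishes almost everywhere on the set where the $\vec X_i$ are linearly dependent. The remaining set is a countable union of sets on which the Gram--Schmidt matrix of the $\vec X_i$ and its inverse are bounded. Since derivations form a module, we may thus assume that the $\vec X_i$ are orthonormal on $E$.

Fix $0<\delta\le1$. Up to a null set, partition $E$ into countably many Borel sets $E'$ of positive measure, on each of which $|\vec X_i-e_i|\le\delta/2$ for some orthonormal vectors $e_1,\dotsc,e_k$. Fix one such set, complete the $e_i$ to an orthonormal basis, and let $\nu=\mu\restrict{E'}/\mu(E')$. There is an $M\ge1$ such that
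\[
\Bigl|\int X_ig\,d\nu\Bigr|\le\frac\delta2L(g)+M\|g\|_\infty
\]
for all $i$ and all Lipschitz functions $g$ on $Z$. Otherwise some sequence of $1$-Lipschitz functions tending uniformly to zero would contradict (D2).

Consequently $(P_N)_\#\nu$ is $(\delta,M)$-invariant along $e_1,\dotsc,e_k$ for every $N\ge k$. Apply Proposition \ref{multilinear}, and replace $e_i$ by $\vec X_i$ at a cost of $C_k\delta$. After enlarging $C_k$, we get
\[
\Bigl|\int\det(X_ig^j)\,d\nu\Bigr|\le C_k\delta^{2^{1-k}}+M'\|g^1\|_\infty
\]
for all $1$-Lipschitz cylinder functions in these coordinates. The constants do not depend on $N$. By (D2), used in one variable at a time, the inequality extends to all $1$-Lipschitz functions on $Z$.

Summing over the sets $E'$, we see that the upper limit of the absolute values of the integrals in \eqref{null} is at most $C_k\delta^{2^{1-k}}\mu(E)$. Let $\delta\to0$.
\end{proof}

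\begin{proof}[Proof of Theorem \ref{euclid}]
The restriction of a metric $k$-current by a constant $(k-1)$-form is a metric $1$-current. So (1) implies (2), by Theorem \ref{onedim}. A $k$-vector $\tau$ lies in $\bigwedge^kV$ exactly when $\tau\restrict\alpha\in V$ for all $\alpha$ in a basis of $(k-1)$-covectors. So (2) implies (3), by the same theorem.

Assume (3). Choose Borel fields $u_1,\dotsc,u_d$ whose nonzero values at $x$ form an orthonormal basis of $V(\mu,x)$. By Theorem \ref{onedim}, each map $g\mapsto\langle d_Vg,u_i\rangle$ is a derivation. Expanding $\tau$ in the wedge products of the $u_i$ shows that the functional in the statement is a $\mu$-precurrent. By Theorem \ref{hilbert} it is a current.
\end{proof}

\begin{proof}[Proof of Theorem \ref{carnot}]
Every current satisfies \eqref{vertical}, by \cite[Theorem 1.4]{Wi}. Conversely, let $T$ be a $\mu$-precurrent satisfying \eqref{vertical}. By inner regularity, the singular part of $\mu$ is concentrated on disjoint compact sets $K_1,K_2,\dotsc$, each of which embeds bi-Lipschitz in a Hilbert space. Each $T\restrict{K_i}$ is a current, by Theorem \ref{hilbert}.

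Let $K_0$ be the complement of their union. Then $\mu\restrict{K_0}$ is absolutely continuous. So $T\restrict{K_0}$ is a precurrent in the sense of \cite{Wi}, and it satisfies \eqref{vertical}. By \cite[Theorem 1.4]{Wi} it is a current. The series $\sum_{i\ge0}T\restrict{K_i}$ converges to $T$ locally in mass, so $T$ is a current.
\end{proof}

\section{Singular precurrents in Carnot groups}\label{singular}

The idea behind Theorem \ref{counter} is that an arbitrarily small tilt turns a commuting pair of directions into a noncommuting pair, while the resulting failure of continuity does not become small with the tilt.

We use coordinates $(x_1,x_2,s)$ on $\Hs^1$, with the left-invariant fields $X_1=\partial_1-\frac{x_2}2\partial_s$ and $X_2=\partial_2+\frac{x_1}2\partial_s$. For $F\colon\Hs^1\to\R^2$, let $\nabla F$ be the matrix $(X_iF^j)$, with the Hilbert--Schmidt norm. The proof of the next lemma repeats, at many scales, the packing of rescaled bumps in \cite[Section 9]{Wi}.

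\begin{lemma}\label{bumps}
There are constants $c_0,C>0$ with the following property. For every bounded open set $\Omega\subset\Hs^1$ and all $\epsilon,\eta\in(0,1]$, there is $F\in C_c^\infty(\Omega;\R^2)$ with
\[
|F|\le\eta,\qquad|\nabla F|\le2,\qquad|F(x,s)-F(x,s')|\le C\epsilon|s-s'|^{1/2},\qquad\int\det\nabla F\ge c_0|\Omega| .
\]
\end{lemma}

\begin{proof}
Since $[X_1,X_2]=\partial_s$, we have $\int\det\nabla(g,h)=-\int g\,\partial_sh$ for $g,h\in C_c^\infty$. Taking $g=-\partial_sh$ and multiplying by a small constant, we get a smooth map $\phi$, compactly supported in the open unit ball, with $|\phi|,|\nabla\phi|,|\partial_s\phi|\le1$ and $\int\det\nabla\phi>0$. Choose $c_0>0$ so that the quadratic form
\[
\mathcal Q(F)=\int\det\nabla F-2c_0\int|\nabla F|^2
\]
is positive at $\phi$.

Start with $F_0=0$. Given $F_n$ with $|\nabla F_n|\le2$, let $\Omega_n=\{p\in\Omega:|\nabla F_n(p)|<1\}$. Stop if $|\Omega_n|\le|\Omega|/2$. Otherwise take a compact subset of $\Omega_n$ of measure at least $|\Omega|/2$, and a maximal $2r_n$-separated set $\{p_i\}$ in it. Here $r_n\le2^{-n-1}\eta$ is small, and $r_n\le r_{n-1}/2$ if $n\ge1$. The open balls of radius $r_n$ about the $p_i$ are disjoint, lie in $\Omega_n$, and have total measure at least $|\Omega|/32$. With $\Delta_r$ denoting the dilations, put
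\[
F_{n+1}=F_n+G_n,\qquad G_n(p)=\epsilon r_n\sum_i\phi\bigl(\Delta_{1/r_n}(p_i^{-1}p)\bigr).
\]
Then $|\nabla F_{n+1}|\le2$.

Both $\mathcal Q(G_n)$ and $\int|\nabla G_n|^2$ are at least $c_1\epsilon^2|\Omega|$, with $c_1>0$ an absolute constant. The gradient of each bump has mean zero, and $\nabla F_n$ is uniformly continuous. So the cross terms between $F_n$ and $G_n$ in both quadratic forms tend to zero with $r_n$. For small $r_n$ we therefore have
\[
\mathcal Q(F_{n+1})\ge\mathcal Q(F_n),\qquad\int|\nabla F_{n+1}|^2\ge\int|\nabla F_n|^2+\tfrac12c_1\epsilon^2|\Omega| .
\]
Since $\int|\nabla F_n|^2\le4|\Omega|$, the process stops, at a map $F$. This map has $\mathcal Q(F)\ge0$ and $\int|\nabla F|^2\ge|\Omega|/2$. Hence $\int\det\nabla F\ge c_0|\Omega|$.

Finally, $|G_n|\le\epsilon r_n$ and $|\partial_sG_n|\le\epsilon/r_n$. So $|F|\le\eta$, and
\[
|F(x,s)-F(x,s')|\le\epsilon\sum_n\min\bigl(2r_n,|s-s'|/r_n\bigr)\le C\epsilon|s-s'|^{1/2}.\qedhere
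\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Constants in this proof depend only on $\G$ and the $u_i$, unless indicated.

\emph{Step 1: a quotient and a tilt.} Choose a nonzero functional $\xi\in V_2^*$, and let $\omega(u,v)=\xi([u,v])$. This is a nonzero alternating form on $V_1$. Let $\G'=V_1\times\R$, with the product
\[
(y,t)(y',t')=\bigl(y+y',\,t+t'+\tfrac12\omega(y,y')\bigr).
\]
The map $\G\to\G'$, $\sum y_i\mapsto(y_1,\xi(y_2))$, is a $1$-Lipschitz homomorphism of Carnot groups that preserves each field $u\in V_1$. We regard functions on $\G'$ as functions on $\G$.

Let $\iota\colon\R^k\to V_1$ be the linear map with $\iota e_i=u_i$, so that $\iota^*\omega=0$. We are free to change the basis of $\spa(u_i)$, since this only multiplies $T$ by a nonzero constant. After doing so, there are linear maps $\iota_\beta$, $0<\beta\le1$, with
\[
\iota_\beta^*\omega=\beta\,dx_1\wedge dx_2,\qquad\iota_\beta\to\iota\ \text{ as }\beta\to0 .
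\]
Indeed, suppose first that $\omega(\cdot,w)$ is nonzero on $\spa(u_i)$ for some $w\in V_1$. Arrange that $\omega(u_1,w)=1$ and $\omega(u_i,w)=0$ for $i\ge2$, and replace $u_2$ by $u_2+\beta w$. If there is no such $w$, choose $w_1,w_2$ with $\omega(w_1,w_2)=1$, and replace $u_i$ by $u_i+\sqrt\beta\,w_i$ for $i=1,2$.

\emph{Step 2: test functions.} Call a finite union of disjoint closed axis-parallel cubes in $[0,1]^k$ a \emph{figure}. Fix a large constant $R$. For smooth $g,h$ on $\G'$, a map $\Phi\colon\R^k\to V_1$ and a set $E\subseteq[0,1]^k$, put
\[
I(g,h;\Phi,E)=\int_E\int_{-R}^R(u_1g\,u_2h-u_2g\,u_1h)(\Phi(x),t)\,dt\,dx .
\]
Let $E$ be a figure and let $\beta$ be small. Let $\Phi$ be smooth and injective, with $|\Phi-\iota|\le1$ and $D\Phi=\iota_\beta$ on $E$. We claim that there are smooth $C_0$-Lipschitz functions $g,h$, of arbitrarily small supremum norm, with
\begin{equation}\label{gain}
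I(g,h;\Phi,E)\ge2c_0|E|-C|\iota_\beta-\iota| .
\end{equation}
The point is that $C_0$ does not depend on $\beta$.

Let $Q$ be one of the cubes of $E$, and write $\Phi(x)=y_0+\iota_\beta x$ on $Q$. The map
\[
\Theta(x,s)=(y_0,0)\,(\iota_\beta x,\beta s)=\bigl(y_0+\iota_\beta x,\ \beta s+\tfrac12\omega(y_0,\iota_\beta x)\bigr)
\]
is a left translate of an injective homomorphism $\Hs^1\times\R^{k-2}\to\G'$. It carries $X_1,X_2$ to the fields $\iota_\beta e_1,\iota_\beta e_2$. As $y_0$ is bounded, we can choose $R$ so that $\Theta$ maps $Q\times\{|\beta s|<1\}$ into $\Phi(Q)\times[-R,R]$.

Let $F$ be given by Lemma \ref{bumps} with $\epsilon=\sqrt\beta$, where $\Omega$ is the product of the projection of $Q$ to $\R^2$ and the interval $\{|\beta s|<1\}$. Regard $F$ as independent of $x_3,\dotsc,x_k$. If $q=p\cdot(x,s)=p\cdot(x,0)\cdot(0,s)$, then
\[
|F(q)-F(p)|\le2|x|+C|\beta s|^{1/2}\le C\operatorname{dist}(\Theta(p),\Theta(q)).
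\]
So $F\circ\Theta^{-1}$ extends to a $C$-Lipschitz map on $\G'$ whose components are bounded by $\eta$. Multiply it by a smooth cutoff in the variable $y$ that equals $1$ near $\Phi(Q)$. Choose the cutoffs for different cubes with disjoint supports, and add the results. For small $\eta$, this gives a pair $(g,h)$ of $C_0$-Lipschitz functions with
\begin{equation}\label{tilted}
\int_E\int_{-R}^R\bigl((\iota_\beta e_1)g\,(\iota_\beta e_2)h-(\iota_\beta e_2)g\,(\iota_\beta e_1)h\bigr)(\Phi(x),t)\,dt\,dx\ge2c_0|E| .
\end{equation}

The derivatives in \eqref{tilted} are taken along the images of the maps $\Theta$. Under locally uniform approximation with bounded Lipschitz constants, they converge weak* on these images, by integration by parts. So we may smooth first $g$ and then $h$, changing the integral by less than $|\iota_\beta-\iota|$. Replacing $\iota_\beta e_i$ by $u_i$ then gives \eqref{gain}.

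\emph{Step 3: the surface.} We use the basic operation from the proof of Alberti's Lusin theorem \cite{Al}. Let $E$ be a figure, let $\epsilon,r>0$, and let $\Lambda\colon\R^k\to V_1$ be linear. Then there are a figure $E'\subseteq E$ and a smooth map $\phi\colon\R^k\to V_1$ with
\[
|E\setminus E'|\le\epsilon,\qquad D\phi=\Lambda\text{ on }E',\qquad|D\phi|\le C(\epsilon)|\Lambda|,\qquad|\phi|\le r .
\]
Here $C(\epsilon)\ge1$ does not depend on $E$ or $r$. To see this, subdivide $E$ into small cubes. On a cube with center $x_0$, multiply $\Lambda(x-x_0)$ by a rescaled copy of a fixed cutoff function.

Let $\kappa>0$ be small, and put $\epsilon_n=2^{-n}\kappa$. Start with $\Phi_0=\iota$ and $E_0=[0,1]^k$. Suppose $D\Phi_{n-1}=\iota$ on the figure $E_{n-1}$. Choose $\beta$ small, with $C(\epsilon_n)|\iota_\beta-\iota|\le\epsilon_n$, and proceed as follows.
\begin{enumerate}
\item Add to $\Phi_{n-1}$ a map $\phi$ as above, with $\epsilon=\epsilon_n$ and $\Lambda=\iota_\beta-\iota$. This gives $\Phi_n'$ and $E_n'\subseteq E_{n-1}$, with $D\Phi_n'=\iota_\beta$ on $E_n'$.
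\item Choose $g_n,h_n$ as in Step 2 for $(\Phi_n',E_n')$, with supremum norms at most $1/n$.
\item Add to $\Phi_n'$ a map $\phi$ with $\epsilon=\epsilon_n$ and $\Lambda=\iota-\iota_\beta$. This gives $\Phi_n$ and $E_n\subseteq E_n'$, with $D\Phi_n=\iota$ on $E_n$.
\end{enumerate}
The derivatives of all these maps are within $2\kappa$ of $\iota$, so the maps are uniformly bi-Lipschitz. We take the numbers $r$ with sum at most $\kappa$. Then $\Phi_n$ converges in $C^1$ to an embedding $\Phi$. The compact set $E=\bigcap E_n$ has $|E|\ge1-2\kappa$, and $D\Phi=\iota$ on $E$.

The integrand of $I(g_n,h_n;\cdot,\cdot)$ is continuous, and it is bounded independently of $n$. Once $g_n,h_n$ are fixed, we take all later numbers $r$ so small that replacing $\Phi_n'$ by $\Phi$ changes $I(g_n,h_n;\Phi_n',E_n')$ by at most $\kappa$. Since $|E_n'\setminus E|\le2\kappa$, inequality \eqref{gain} gives, for small $\kappa$,
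\begin{equation}\label{failure}
I(g_n,h_n;\Phi,E)\ge2c_0-C\kappa\ge c_0\qquad\text{for all }n .
\end{equation}

\emph{Step 4: the precurrent.} Choose linear coordinates $y^l$ on $\mathfrak v$, adapted to the layers, one of which is $t=\xi(y_2)$. Let $B\subset\mathfrak v$ be the box on which $|t|\le R$ and the other coordinates lie in $[0,1]$. Let $m$ be the image of Lebesgue measure on $\R^k\times\mathfrak v$ under the $C^1$ embedding $\Phi\times\mathrm{id}$. Let $\mu$ be the restriction of $m$ to $\Phi(E)\times B$.

In exponential coordinates, the field $u\in V_1$ has the form $\partial_u+\sum_lp_l^u\,\partial/\partial y^l$, where the polynomial $p_l^u$ does not depend on $y^l$. It follows that the horizontal field equal to $\partial_i\Phi(x)$ at the points $(\Phi(x),y)$ is tangent to $\Phi(\R^k)\times\mathfrak v$, and that it has zero divergence with respect to $m$. It thus defines a horizontal locally normal $1$-current. By \cite[Theorem 1.6]{Wi} this is a Carnot--Carath\'eodory current, and by smooth approximation its mass is at most $Cm$. Restricting it to $\Phi(E)\times B$, we see that $u_i$ is a derivation with respect to $\mu$.

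Thus $T=u_1\wedge\dotsb\wedge u_k\,\mu$ is a $\mu$-precurrent. For vertical $\theta$ we have $\theta(u_i)=0$ and $d\theta(u_i,u_j)=-\theta([u_i,u_j])=0$, so \eqref{vertical} holds. As a classical current, $T$ is the push-forward under $\Phi\times\mathrm{id}$ of a compactly supported Lebesgue integrable $k$-vector field. Hence it is a flat chain.

Finally, let $\pi^j$ be linear functionals on $V_1$ with $\pi^j(u_i)=\delta_i^j$, and let $f\in C_c^\infty(\G)$ equal $1$ on the support of $\mu$. By \eqref{failure},
\[
T(f\,dg_n\wedge dh_n\wedge d\pi^3\wedge\dotsb\wedge d\pi^k)=I(g_n,h_n;\Phi,E)\ge c_0 .
\]
The smooth functions $g_n,h_n$ tend to zero in $\liploc(\G)$. So no current agrees with $T$ on smooth forms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{question}]
Flat chains of finite mass are Riemannian metric currents. So for $k\ge2$ the corollary follows from Theorem \ref{counter}.

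For $k=1$, let $E\subset[0,1]$ be the Cantor set obtained by removing, at step $j\ge1$, a middle open interval of length $4^{-j}$ from each remaining interval. Then $|E|=\frac12$. Choose a nonzero $u\in V_1$ and a nonzero $\zeta$ in the last layer $V_r$, where $r\ge2$. Put
\[
\gamma(x)=\exp\bigl(xu+|[0,x]\setminus E|\,\zeta\bigr).
\]
Since $\zeta$ is central, $\gamma'=u$ almost everywhere on $E$. So integration over $\gamma|_E$ is a Riemannian rectifiable current $T$ satisfying \eqref{vertical}.

For $x\in E$, let $g_n(\gamma(x))$ be the left endpoint of the interval of step $n$ that contains $x$. Suppose $x,x'\in E$ are first separated at step $j$. Then the values of $g_n$ differ by at most $2^{1-j}$, while the Carnot--Carath\'eodory distance from $\gamma(x)$ to $\gamma(x')$ is at least $c4^{-j/r}\ge c2^{-j}$. So the $g_n$ are uniformly Lipschitz on $\gamma(E)$. They are locally constant there, and they converge uniformly to a horizontal coordinate $\pi$ with $\pi(u)=1$.

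A Carnot--Carath\'eodory current inducing $T$ would be supported on $\gamma(E)$. By locality it would vanish on each $dg_n$, and by continuity on $d\pi$. But $T(d\pi)=|E|=\frac12$.
\end{proof}

\end{document}
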